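\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ql}{\mathbb{Q}_{\ell}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tate}{\mathrm{Tate}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Birch and Swinnerton-Dyer over Shimura varieties mod $p$]{The Birch and Swinnerton-Dyer conjecture for abelian schemes of higher weights over Shimura varieties mod $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

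\subjclass[2020]{Primary 11G40, 14G35; Secondary 14C25, 11G18}
\keywords{Birch and Swinnerton-Dyer conjecture, Tate conjecture, Hodge type Shimura varieties, basic locus, Lefschetz theorems}

\begin{abstract}
We prove the rank part of the Birch and Swinnerton-Dyer conjecture, in Tate's form, for a large class of non-isotrivial abelian varieties in characteristic $p$, over every finitely generated extension of their field of definition. They come from mod $p$ fibres of Hodge type Shimura varieties, and include the generic principally polarized abelian variety of any dimension $g\geq 4$. The rational points are constructed on the basic locus and then extended by a Lefschetz theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $T$ be a smooth variety over a finite field, with function field $K$, and let $B$ be an abelian scheme over $T$. Tate's form \cite{Tat65} of the conjecture of Birch and Swinnerton-Dyer is the equality
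\begin{equation}\label{bsd}
\operatorname{ord}_{s=\dim T}L(B,s)=\operatorname{rank}B(K),\qquad L(B,s)=\prod_{x\in|T|}\det\big(1-N(x)^{-s}\mathrm{Frob}_x\mid \HH^1(B_{\bar x},\ql)\big)^{-1}.
\end{equation}
It is a case of the Tate conjecture for divisors. The left side is at least the right side, so the problem is to construct rational points.

For isotrivial $B$ the points come from Tate's isogeny theorem \cite{Tat66}; see Milne \cite{Mil} and Keller \cite{Kel}. Other known cases use a special feature of the total space, which may be a K3 surface \cite{ASD} or be dominated by a product of curves \cite{Ulm}. Such features are lost when $K$ is replaced by a general finite extension.

On mod $p$ fibres of Shimura varieties, Xiao and Zhu \cite{XZ} construct algebraic cycles from the geometric Satake equivalence. Their cycles lie in the basic locus, and account for the Tate classes of middle degree when the Satake parameter is general. Yu \cite{Yu} extends the underlying Jacquet-Langlands transfer to the local systems $\mathcal{L}_W$ of higher weights; see \cite{vHS} for later developments. The classes in $\HH^1$ with coefficients in $\mathcal{L}_W$, which govern \eqref{bsd}, are of a different kind. They are never supported on a proper closed subset. In this paper we show that they can nevertheless be reached from the basic locus, by restricting them to it.

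\subsection{Main theorem}
\subsubsection{Statement of the Main Theorem}
Let $(G,X)$ be a Shimura datum of Hodge type with Hodge cocharacter $\mu$. Fix a small level which is hyperspecial at a prime $p>2$. Let $\Sh$ be the special fibre over $k=\bar{\F}_p$ of the canonical integral model \cite{Kis}, and let $d>0$ be its dimension.

Let $J$ be the inner form of $G_{\Q_p}$ attached to the basic Newton stratum. Write $J_{\mathrm{ad}}=\prod J_i$ as a product of $\Q_p$-simple groups, and let $\mu_i$ be the corresponding components of $\mu$. Put
$$
r=\min\{\operatorname{rank}_{\Q_p}J_i : \mu_i\neq 1\}.
$$
Fix $\ell\neq p$. We say that an abelian scheme $B$ over $\Sh$, or over a connected component of it, has \emph{weight} $W$ if $V_\ell B\cong\mathcal{L}_W$ for the representation $W$ of $G_{\ql}$. The universal abelian scheme is an example.

\begin{theorem}\label{main}
Assume that $\Sh$ is proper or is a Siegel modular variety.
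\begin{itemize}
\item[(1)] Let $B$ be an abelian scheme of any weight. Let $T$ be a smooth variety over $k$, and let $T\rightarrow\Sh$ be a morphism whose image has codimension at most $r-2$. Then \eqref{bsd} holds for every model of $(T,B_T)$ over a finite field. In particular, if $r\geq2$, then \eqref{bsd} holds for $B$ over every finitely generated extension of the function field of a component of $\Sh$.
\item[(2)] Let $E/F$ be a CM extension with $F\neq\Q$, such that $p$ is unramified in $E$ and every prime of $F$ above $p$ is inert in $E$. Let $V$ be a hermitian space of dimension $n\geq5$, of signature $(n-1,1)$ at one real place and definite at the others. Let $f$ be the degree of the prime of $F$ above $p$ determined by that place. Let $Y$ be a component of the mod $p$ fibre of the unitary Shimura variety of $V$, at a sufficiently small level prime to $p$, and let $Y_{\mathbb C}$ be the corresponding complex variety. For $1\leq m\leq f$ there is an abelian scheme $B_m$ over $Y$ of weight $V^{\otimes_E m}\otimes\ql$, and
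$$
\operatorname{rank}B_m(k(Y))=\dim_{\Q}\HH^1(Y_{\mathbb{C}},V^{\otimes_E m})>0 .
$$
\end{itemize}
\end{theorem}

For the Siegel variety of genus $g$ one has $r=\lfloor g/2\rfloor$. So the generic principally polarized abelian variety of dimension $g\geq4$ in odd characteristic satisfies \eqref{bsd} over every finitely generated field over which it is defined. For unitary groups in $n$ variables at inert primes one has $r\geq\lfloor (n-1)/2\rfloor$. For orthogonal groups of signature $(n,2)$ one has $r\geq (n-2)/2$ at every good prime.

In (1), the map $T\to\Sh$ may be wildly ramified or inseparable, and the cohomology of $T$ need not have any automorphic description. There is no bound on $\dim B$ in terms of $\dim T$.

For $m=1$, the points in (2) do not come from characteristic zero, where the Mordell-Weil group is finite \cite{MT}. Shioda \cite{Shi} found such a jump in rank for the universal elliptic curve of level $4$; see also \cite{Lod}.

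We state the limits of the method. It needs a base of dimension at least three, so it says nothing about \eqref{bsd} over function fields of curves. It gives nothing when $r\leq1$, as happens for signature $(n-1,1)$ at split primes. It also does not remove the genericity hypothesis of \cite{XZ} in the middle degree.

\subsubsection{Strategy of Proof}
Part (1) is deduced from the following statement, which does not involve Shimura varieties. A set of negative dimension is understood to be empty.

\begin{theorem}\label{key}
Let $\bar Y\subset\PP^N_k$ be a closed subscheme, $Y\subset\bar Y$ an open subscheme, and $B$ an abelian scheme over $Y$. Let $H_1,\dots,H_c$ be hyperplanes, and put $\bar Y_i=\bar Y\cap H_1\cap\dots\cap H_i$ and $Y_i=\bar Y_i\cap Y$. Let $e\geq c+2$ be an integer. Assume that
\begin{itemize}
\item[(a)] $V_\ell B$ becomes constant on some scheme of finite type which surjects onto $Y_c$;
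\item[(b)] $\dim(\bar Y_i\setminus Y_i)\leq e-i-4$ for $0\leq i<c$.
\end{itemize}
Let $T$ be a smooth variety with a morphism to $Y$ whose image has dimension at least $e$. Then \eqref{bsd} holds for every model of $(T,B_T)$ over a finite field.
\end{theorem}

Over $Y_c$, Tate's theorem provides the required sections. We then climb back through the hyperplanes one at a time. At each step we glue sections on the components of a divisor, extend a multiple of the result to the formal neighbourhood of the divisor, and algebraize.

The pattern of the last two operations is that of Grothendieck's Lefschetz theorem for Picard groups \cite{SGA2}. Morrow \cite{Mor} and Ambrosi \cite{Amb} use hyperplane sections to reduce the Tate conjecture for divisors to surfaces, and Krishnamoorthy and P\'al \cite{KP} extend abelian schemes from ample divisors by formal methods.

In our setting the hyperplanes are prescribed and $T$ is arbitrary. On a smooth model of $T$ the divisor is therefore reducible, non-reduced and not ample, and the obstruction groups need not vanish in any degree. We show that the transition maps between these groups vanish, which suffices. Contracted components of the divisor are handled by Zarhin's theorem.

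For a Shimura variety, the hyperplanes are the generalized Hasse invariants of Boxer \cite{Box} and Goldring-Koskivirta \cite{GK}. They cut out the union of the Ekedahl-Oort strata of dimension at most $r$, and this union lies in the basic locus.

\subsection{Plan of the paper}
In \S2 we translate \eqref{bsd} into a statement on Tate classes and prove two lemmas about them. In \S3 we prove the Lefschetz theorem for sections of abelian schemes. Theorem \ref{key} is proved in \S4. In \S5 we apply it to Shimura varieties and prove Theorem \ref{main}.

\subsection{Notations}
Throughout, $k=\bar{\F}_p$ and $\ell\neq p$. In \S\S2--4 the prime $p$ is arbitrary. Schemes are separated and of finite type over $k$ unless another base is named, and varieties are integral. For an abelian scheme $B$ we write $\V=V_\ell B$, a lisse sheaf pure of weight $-1$. We keep the letters $B$ and $\V$ for their pullbacks.

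Any finite diagram of such objects descends to a finite field. Frobenius and weights \cite{Del} refer to such a descent. We use de Jong's theorem \cite{dJ} without further comment: every variety admits a projective, surjective, generically finite morphism from a smooth variety.

\section{Tate Classes and Mordell-Weil Groups}
\subsection{The Kummer map}
Let $B$ be an abelian scheme over a scheme $T$. The Kummer sequence gives a map
$$
\kappa:B(T)\otimes\ql\longrightarrow\HH^1(T,\V)
$$
which commutes with pullback.

\begin{definition}
A cohomology class is a \emph{Tate class} if it is killed by $(\mathrm{Frob}^a-1)^b$ for some $a,b\geq1$. If $T$ is a variety, a class in $\HH^1(T,\V)$ is \emph{algebraic} if its restriction to some dense open $U$ lies in $\kappa(B(U)\otimes\ql)$.
\end{definition}

The first notion does not depend on the model over a finite field. Note that it allows generalized eigenvectors. The image of $\kappa$ consists of Tate classes.

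We will use the isogeny theorem of Tate, Zarhin and Mori (\cite{Tat66}, \cite[Ch.~XII]{MB}). For abelian varieties $A,B$ over a finitely generated field $K$ of characteristic $p$, it says that $\Hom(A,B)\otimes\ql=\Hom_{\mathrm{Gal}_K}(V_\ell A,V_\ell B)$. For abelian schemes over a smooth variety $T$ over $k$, it gives
\begin{equation}\label{zarhin}
\Hom_T(A,B)\otimes\ql=\Hom_T(V_\ell A,V_\ell B)^{\Tate}.
\end{equation}
Indeed, $\Hom_T(V_\ell A,V_\ell B)$ embeds in the analogous space for a closed fibre, so Frobenius acts semisimply on it.

We also note the following. Suppose that $g:T'\to T$ is a finite universal homeomorphism. Then
\begin{equation}\label{insep}
p^aB(T')\subset g^*B(T)\quad\text{for some }a.
\end{equation}
To see this, choose $g':T\to T'$ such that both composites of $g$ and $g'$ are the $a$-th power of the absolute Frobenius. For $s\in B(T')$, the map $s\circ g'$ is a section of $B^{(p^a)}$ over $T$. Its image under the Verschiebung $B^{(p^a)}\to B$ pulls back to $p^as$.

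\begin{lemma}\label{basic}
Let $B$ be an abelian scheme over a variety $T$.
\begin{itemize}
\item[(1)] Suppose that $T$ is smooth. Then $\kappa$ is injective, and its image is the set of algebraic classes. Every Tate class on a dense open subset extends to a Tate class on $T$.
\item[(2)] Let $T'\to T$ be a dominant morphism of varieties. A class on $T$ is algebraic if and only if its pullback to $T'$ is algebraic.
\item[(3)] If $\V$ is constant, every Tate class in $\HH^1(T,\V)$ is algebraic.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Let $U\subset T$ be dense open. Weil's extension theorem gives $B(T)=B(U)=B(k(T))$. By the Lang-N\'eron theorem, this group is an extension of a finitely generated group by the group of $k$-points of an abelian variety. The latter is divisible and torsion. So $B(T)\otimes\ql$ is obtained by inverting $\ell$ in the $\ell$-adic completion of $B(T)$, and $\kappa$ is injective.

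The restriction $\HH^1(T,\V)\to\HH^1(U,\V)$ is injective, which identifies the image of $\kappa$. By purity, its cokernel embeds in a sum of groups $\HH^0(D,\V)(-1)$, where $D$ is a smooth open part of a divisor. These have weight $1$, so Tate classes extend.

(2) Suppose that the pullback is algebraic. Shrink $T'$ so that it lies in the image of $\kappa$, and replace $T'$ by a subvariety which is generically finite and dominant over $T$. After shrinking $T$, the map is the composite of a finite universal homeomorphism and a finite \'etale map. Use \eqref{insep} for the first and the trace for the second. The converse is clear.

(3) By (2) we may assume that $T$ is open in a smooth projective variety $\bar T$. Fix $t\in T(k)$. The isomorphism from the constant sheaf $V_\ell B_t$ to $\V$ which is the identity at $t$ is a Tate class. By \eqref{zarhin}, $B$ is isogenous to $B_t\times T$, so we may assume that they are equal. By (1), a Tate class extends to
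$$
\HH^1(\bar T,V_\ell B_t)=\Hom(V_\ell\mathrm{Alb}(\bar T),V_\ell B_t).
$$
By Tate's theorem it is a $\ql$-combination of the classes of maps $\bar T\to\mathrm{Alb}(\bar T)\to B_t$.
\end{proof}

\begin{proposition}\label{translate}
Let $T$ be a smooth variety. If every Tate class in $\HH^1(T,\V)$ is algebraic, then \eqref{bsd} holds for every model $(T_0,B_0)$ of $(T,B)$ over a finite field $\F_q$.
\end{proposition}
\begin{proof}
Let $n=\dim T$. The trace formula gives
$$
L(B_0,s)=\prod_i\det\big(1-q^{-s}\mathrm{Frob}\mid\HH^i_c(T,\V^\vee)\big)^{(-1)^{i+1}}.
$$
The group $\HH^i_c(T,\V^\vee)$ has weights at most $i+1$, and is pure of weight $2n+1$ for $i=2n$. So the eigenvalue $q^n$ can occur only for $i=2n-1$. By Poincar\'e duality, the order of vanishing at $s=n$ is the dimension of the generalized $1$-eigenspace of Frobenius on $\HH^1(T,\V)$.

By hypothesis and Lemma \ref{basic}(1), this is the generalized $1$-eigenspace on $B(T)\otimes\ql$. Frobenius has finite order on the latter space, and its invariants are $B_0(\F_q(T_0))\otimes\ql$.
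\end{proof}

\subsection{Connected fibres}
\begin{lemma}\label{fibres}
Let $\pi:X\to S$ be a projective morphism, $B$ an abelian scheme over $S$, and $\alpha\in\HH^1(X,\V)$ a Tate class. Let $Z,Z'\subset X$ be subvarieties whose generic points have the same image $s\in S$. Assume that the fibre $X_s$ is geometrically connected. Then $\alpha|_Z$ is algebraic if and only if $\alpha|_{Z'}$ is algebraic.
\end{lemma}
\begin{proof}
Embed $k(Z)$ and $k(Z')$ over $k(s)$ in one algebraically closed field. This gives two points of a geometric fibre of $\pi$. They are joined by a chain of images of smooth projective connected curves. Spreading out, we obtain a smooth variety $S'\to S$ and $S$-morphisms $x_0,\dots,x_n:S'\to X$ with the following properties. The map $x_0$ dominates $Z$, and $x_n$ dominates $Z'$. For each $j$ there is a smooth projective curve $C\to S'$ with connected fibres, with an $S$-morphism $C\to X$ and two sections which induce $x_j$ and $x_{j+1}$.

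By Lemma \ref{basic}(2), it suffices to show that $x_j^*\alpha-x_{j+1}^*\alpha$ is algebraic on $S'$. Let $A$ be the Jacobian of $C/S'$. The Leray spectral sequence gives an exact sequence
$$
\HH^1(S',\V)\longrightarrow\HH^1(C,\V)\longrightarrow\Hom_{S'}(V_\ell A,\V).
$$
By \eqref{zarhin}, the image of $\alpha|_C$ on the right comes from $\Hom_{S'}(A,B)\otimes\ql$. Composing with an Abel-Jacobi map $C\to A$, we find $b\in B(C)\otimes\ql$ such that $\alpha|_C-\kappa(b)$ is pulled back from $S'$. That class has the same restriction to both sections. So $x_j^*\alpha-x_{j+1}^*\alpha$ is the difference of the two restrictions of $\kappa(b)$.
\end{proof}

\subsection{Gluing}
\begin{lemma}\label{glue}
Let $B$ be an abelian scheme over a reduced scheme $D$. Let $\alpha\in\HH^1(D,\V)$ be a Tate class which is algebraic on each irreducible component of $D$. Then $\alpha\in\kappa(B(D)\otimes\ql)$.
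\end{lemma}
\begin{proof}
Choose a proper hypercovering $D_\bullet\to D$ with smooth terms, such that each component of $D_0$ dominates a component of $D$. Let
$$
P=\ker\big(d_0^*-d_1^*:B(D_0)\to B(D_1)\big).
$$
By Lemma \ref{basic}, we have $\alpha|_{D_0}=\kappa(b)$ for some $b\in B(D_0)\otimes\ql$. Since $\kappa$ is injective on $D_1$, we have $b\in P\otimes\ql$.

An element $s\in P$ is a morphism $D_0\to B$ over $D$ which is constant on the geometric fibres of $D_0\to D$. Its reduced image is proper and universally bijective over $D$, so it is a finite universal homeomorphism onto $D$. By \eqref{insep}, a nonzero multiple of $s$ comes from $B(D)$. Thus $b$ comes from some $b'\in B(D)\otimes\ql$.

The Tate class $\alpha-\kappa(b')$ vanishes on $D_0$. By cohomological descent,
\begin{equation}\label{kernel}
\ker\big(\HH^1(D,\V)\to\HH^1(D_0,\V)\big)\ \text{ is a subquotient of }\ \HH^0(D_1,\V).
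\end{equation}
The last group has weight $-1$. Hence $\alpha=\kappa(b')$.
\end{proof}

\section{A Lefschetz Theorem for Sections of Abelian Schemes}
\subsection{Threefolds}
We use two classical results.

The first is Grauert-Riemenschneider vanishing for surfaces, which holds in every characteristic \cite[Theorem 2.3]{Lip}. If $\rho$ is a proper birational morphism from a regular scheme to an excellent normal local scheme of dimension two, and $\omega$ is a dualizing sheaf on the source, then $R^1\rho_*\omega=0$.

The second is due to Hironaka and Matsumura \cite[(2.7), (3.3)]{HM}. Let $X\to\PP^n$ be a proper surjective morphism from a variety over a field, and let $\hat X$ be the completion of $X$ along the preimage of a linear subspace of positive dimension. Then every formal rational function on $\hat X$ is a rational function on $X$.

\begin{proposition}\label{threefold}
Let $\Omega$ be an infinite field of characteristic $p$, and let $X$ be a regular integral projective threefold over $\Omega$. Let $\pi:X\to\PP^N_\Omega$ be generically finite onto its image, and let $B$ be an abelian scheme over $\pi(X)$. Let $D\subset X$ be the pullback of a hyperplane not containing $\pi(X)$.

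For each $s\in B(D_{\mathrm{red}})$ there is an integer $a$ such that $p^as$ extends to a section $\hat s$ of $B$ over the completion $\hat X$ of $X$ along $D$. Moreover $\hat s$ is induced by a rational section of $B$ over $X$.
\end{proposition}
\begin{proof}
Let $L=\pi^*\cO(1)$, let $h\in\HH^0(X,L)$ be the equation of $D$, and let $\cI\cong L^{-1}$ be its ideal. Let $\cE$ be the Lie algebra of $B_X$.

\emph{Step 1. Negative twists.} Put $M^i_m=\HH^i(X,\cE\otimes\cI^m)$. The inclusion $\cI^m\subset\cI^{m-1}$ induces a map $h:M^i_m\to M^i_{m-1}$.

Let $\rho:X\to X'$ be the first map in the Stein factorization of $\pi$. It is birational, and $X'$ is normal. We have $\cE=\rho^*\cE'$ and $L=\rho^*L'$, with $\cE'$ locally free and $L'$ ample. Serre duality on $X$ and Serre vanishing on $X'$ give, for large $m$,
$$
(M^i_m)^\vee=\HH^0\big(X',R^{3-i}\rho_*\omega_X\otimes\cE'^\vee\otimes L'^{\,m}\big).
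$$
For $j\geq1$, the sheaf $R^j\rho_*\omega_X$ vanishes at all points of codimension at most two, by the vanishing theorem for surfaces. So it has finite support. Split it into the part supported on $h=0$ and the part supported away from it.

We obtain an integer $c$ with the following property. For $i=1,2$ and large $m$, the space $M^i_m$ is a direct sum of two parts, compatibly with $h$. On the first part $h^c=0$, and on the second part $h$ is bijective.

\emph{Step 2. The obstruction groups.} Put $b=2c+1$ and $N_m=\HH^1(X,\cE\otimes\cI^m/\cI^{m+b})$. There are exact sequences, compatible with the transition maps,
$$
0\to\operatorname{coker}\big(h^b:M^1_{m+b}\to M^1_m\big)\to N_m\to\ker\big(h^b:M^2_{m+b}\to M^2_m\big)\to0 .
$$
By Step 1, for large $m$ the transition map $N_m\to N_{m-c}$ is zero on both outer terms. Therefore
\begin{equation}\label{prozero}
N_m\longrightarrow N_{m-2c}=\HH^1(X,\cE\otimes\cI^{m-2c}/\cI^{m+1})\quad\text{is zero for }m\geq m_0,
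\end{equation}
for some $m_0$, which we take larger than $4c$.

\emph{Step 3. Formal extension.} The group $B$ is smooth and commutative. For $u\leq v\leq 2u$ we thus have an exact sequence of Zariski sheaves
$$
0\to\cE\otimes\cI^u/\cI^v\to B(\cO_X/\cI^v)\to B(\cO_X/\cI^u)\to0,
$$
and there is a similar sequence for any square-zero thickening. The obstruction to lifting a section is its image under the connecting homomorphism. It lies in a group killed by $p$. The scheme $m_0D$ is reached from $D_{\mathrm{red}}$ by finitely many square-zero thickenings, so some $p^as$ lifts to a section $s_{m_0}\in B(m_0D)$.

Suppose that $s_m\in B(mD)$ is given, with $m\geq m_0$. The obstruction to lifting it to $(m+b)D$ lies in $N_m$. Its image in $N_{m-2c}$ is the obstruction to lifting $s_m|_{(m-2c)D}$ to $(m+1)D$. This image is zero by \eqref{prozero}. So there is a section $s_{m+1}\in B((m+1)D)$ which agrees with $s_m$ on $(m-2c)D$.

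The restrictions of the $s_m$ to any fixed thickening of $D$ are eventually constant. They define $\hat s\in B(\hat X)$, which extends $p^as$.

\emph{Step 4. Algebraization.} Choose three linear forms which have no common zero with $h$ on $\pi(X)$. Together with $h$ they define a surjection $X\to\PP^3_\Omega$ under which $D$ is the preimage of a plane. The abelian scheme $B_X$ is projective, since $X$ is normal. Embed it in a projective space. The ratios of the homogeneous coordinates of $\hat s$ are formal rational functions on the connected regular formal scheme $\hat X$. By the theorem of Hironaka and Matsumura they are rational functions on $X$. They define the required rational section.
\end{proof}

\subsection{Higher dimensions}
We pass to arbitrary dimension by cutting with a generic linear space. This also allows a boundary of large codimension.

\begin{proposition}\label{lefschetz}
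Let $\bar S\subset\PP^N_k$ be a closed subvariety of dimension $e\geq3$, and let $S\subset\bar S$ be open with $\dim(\bar S\setminus S)\leq e-4$. Let $B$ be an abelian scheme over $S$. Let $X$ be a smooth variety, and let $\pi:X\to S$ be projective, surjective and generically finite. Let $D\subset X$ be the reduced preimage of a hyperplane not containing $S$.

If a class $\alpha\in\HH^1(X,\V)$ satisfies $\alpha|_D\in\kappa(B(D)\otimes\ql)$, then $\alpha\in\kappa(B(X)\otimes\ql)$.
\end{proposition}
\begin{proof}
Let $\Omega$ be the function field of the space of $(e-3)$-tuples of hyperplanes in $\PP^N$. Let $X_3\subset X_\Omega$ be the preimage of the intersection of the generic tuple, and let $D_3$ be the reduced preimage of $D$ in $X_3$.

The scheme $X_3$ is the generic fibre of an incidence variety, which is a Zariski locally trivial $(\PP^{N-1})^{e-3}$-bundle over $X$. So $X_3$ is a regular integral threefold over $\Omega$, and its function field is purely transcendental over $k(X)$. An abelian variety contains no rational curves. It follows that every rational section of $B$ over $X_3$ comes from $B(k(X))=B(X)$.

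The generic linear space misses $\bar S\setminus S$, so $X_3$ is projective. Proposition \ref{threefold} now shows that, for every $s\in B(D)$, a nonzero multiple of $s|_{D_3}$ is the restriction of an element of $B(X)$. After subtracting an element of $\kappa(B(X)\otimes\ql)$ from $\alpha$, we may therefore assume that $\alpha$ vanishes on $D_{3,\bar\Omega}$.

Let $X'\to X$ be a connected finite \'etale cover. By Bertini's irreducibility theorem, $X'\times_XX_{3,\bar\Omega}$ is irreducible. It is projective, and its image in $\PP^N$ has dimension three. So the preimage of any hyperplane in it is connected; see \cite[Th\'eor\`emes 6.3 and 7.1]{Jou} for both facts. Thus $X'\times_XD_{3,\bar\Omega}$ is connected.

This shows that $\pi_1(D_{3,\bar\Omega})\to\pi_1(X)$ is surjective. Hence $\HH^1(X,\V)\to\HH^1(D_{3,\bar\Omega},\V)$ is injective, and $\alpha=0$.
\end{proof}

\section{Key theorem}
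\subsection{Set up}
We keep the notation and hypotheses of Theorem \ref{key}. For $0\leq i\leq c$, consider the following assertion.
\begin{itemize}
\item[$(\mathrm{P}_i)$] For every variety $T$ with a morphism to $Y_i$ whose image has dimension at least $e-i$, every Tate class in $\HH^1(T,\V)$ is algebraic.
\end{itemize}
By Proposition \ref{translate}, Theorem \ref{key} follows from $(\mathrm{P}_0)$.

\subsection{Proof of Theorem \ref{key}}
We use descending induction on $i$. By hypothesis (a), every variety mapping to $Y_c$ is dominated by a variety on which $\V$ is constant. So $(\mathrm{P}_c)$ follows from Lemma \ref{basic}(2) and (3).

Let $i<c$, and assume $(\mathrm{P}_{i+1})$. Let $T\to Y_i$ have image of dimension $e'\geq e-i$, so that $e'\geq3$. Let $\alpha$ be a Tate class on $T$. If the image lies in $H_{i+1}$, then $(\mathrm{P}_{i+1})$ applies. Assume that it does not.

\subsubsection{} We first reduce to the generically finite case. Shrink $T$, compactify it over $Y_i$, and take an alteration. By Lemma \ref{basic}(1) and (2), we may then assume that $T$ is smooth and projective over $Y_i$.

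Let $T\to S'\to Y_i$ be the Stein factorization. Choose a subvariety $Z\subset T$ which is dominant and generically finite over $S'$. By Lemma \ref{fibres}, applied to the two subvarieties $Z$ and $T$, it suffices to prove that $\alpha|_Z$ is algebraic. Replace $T$ by an alteration of $Z$.

We may thus assume that $T$ is smooth of dimension $e'$, projective over $Y_i$, and generically finite onto its image $S$. Let $T\to S'\to S$ be the new Stein factorization.

\subsubsection{} Let $D\subset T$ be the reduced preimage of $H_{i+1}$. We claim that $\alpha$ is algebraic on every irreducible component $Z$ of $D$. The image of $Z$ may have small dimension, so the induction hypothesis does not apply to $Z$ directly.

Let $s\in S'$ be the image of the generic point of $Z$. The preimage of $H_{i+1}$ in $S'$ is a Cartier divisor. So $s$ lies on a component of it of dimension $e'-1$. Choose a component $Z_1$ of $D$ which maps onto that component. Since $S'\to S$ is finite, the image of $Z_1$ in $Y_{i+1}$ has dimension $e'-1\geq e-(i+1)$. By $(\mathrm{P}_{i+1})$, the class $\alpha|_{Z_1}$ is algebraic.

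By Lemma \ref{glue}, it lies in $\kappa(B(Z_1)\otimes\ql)$. Hence $\alpha$ is algebraic on every subvariety of $Z_1$. One such subvariety has its generic point above $s$. The fibres of $T\to S'$ are geometrically connected, so Lemma \ref{fibres} shows that $\alpha|_Z$ is algebraic. This proves the claim.

\subsubsection{} By the claim and Lemma \ref{glue}, we have $\alpha|_D\in\kappa(B(D)\otimes\ql)$. Let $\bar S$ be the closure of $S$ in $\PP^N$. Since $S$ is closed in $Y_i$, hypothesis (b) gives
$$
\dim(\bar S\setminus S)\leq\dim(\bar Y_i\setminus Y_i)\leq e-i-4\leq e'-4 .
$$
So Proposition \ref{lefschetz} applies to $T\to S$, and $\alpha$ is algebraic. This proves $(\mathrm{P}_i)$, and with it Theorem \ref{key}. \qed

\section{Abelian schemes over Shimura varieties}
\subsection{Preliminaries}
We return to the setting of Theorem \ref{main}. Let $\breve\Q_p=W(k)[1/p]$, with Frobenius $\sigma$. Let $I$ be an Iwahori subgroup of the hyperspecial subgroup $\breve K\subset G(\breve\Q_p)$, defined over $\mathbb{Z}_p$. Since $\mu$ is minuscule, the double coset $\breve K\mu(p)\breve K$ contains a representative $\tau$ of an element of length zero of the extended affine Weyl group. The element $\tau$ is basic, and $J$ is its $\sigma$-centralizer.

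We use the following facts about the Ekedahl-Oort stratification $\Sh=\bigsqcup_w\Sh_w$.
\begin{itemize}
\item[(EO1)] The index $w$ runs over the shortest coset representatives in the Weyl group modulo the stabilizer of $\mu$, up to a twist by $\sigma$. The stratum $\Sh_w$ has dimension equal to the length $l(w)$, and its closure is the union of $\Sh_w$ and strata of smaller length. At a point of $\Sh_w$, the crystalline Frobenius is $\breve K$-$\sigma$-conjugate to an element of $Iw\tau I$. See \cite[Theorem 1.1]{Vie}, \cite{VW}, \cite{Zha} and \cite{Wor}.
\item[(EO2)] Some power of the Hodge line bundle $\omega$ has a section on the closure of $\Sh_w$ whose non-vanishing locus is exactly $\Sh_w$. See \cite{Box} and \cite{GK}.
\item[(EO3)] In the Siegel case, the stratification and these sections extend to the minimal compactification, with the same properties \cite{Box}. A boundary point with abelian part $A'$ is placed in the stratum of the product of $A'$ with an ordinary abelian variety. By the dimension formula of \cite{Oor}, the boundary part of the extended stratum $w$ has dimension at most $l(w)-g$.
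\end{itemize}
Let $\overline{\Sh}$ be $\Sh$ in the proper case, and the minimal compactification in the Siegel case. The bundle $\omega$ is ample on it. Let $\overline{\Sh}_{\leq j}$ be the reduced union of the extended strata of length at most $j$, and let $\Sh_{\leq j}$ be its intersection with $\Sh$. The next lemma is the gluing of Hasse invariants used in \cite{Box}.

\begin{lemma}\label{hasse}
There are a projective embedding of $\overline{\Sh}$ and hyperplanes $H_1,\dots,H_d$ such that $\overline{\Sh}\cap H_1\cap\dots\cap H_i=\overline{\Sh}_{\leq d-i}$ as sets, for every $i$.
\end{lemma}
\begin{proof}
Let $l(w)=j$. The section attached to $w$ vanishes at every point where the closure of its stratum meets the closure of another stratum of length at most $j$. So a power of it extends by zero to $\overline{\Sh}_{\leq j}$. Take such powers of a common degree, and add them over all $w$ of length $j$. The result is a section on $\overline{\Sh}_{\leq j}$ with zero set $\overline{\Sh}_{\leq j-1}$. Since $\omega$ is ample, a further power lifts to $\overline{\Sh}$. Finally, raise these $d$ sections to powers lying in one very ample power of $\omega$.
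\end{proof}

The following argument is standard; compare \cite{GH} and \cite{GHN}.

\begin{lemma}\label{small}
The subset $\Sh_{\leq r}$ is contained in the basic locus.
\end{lemma}
\begin{proof}
The automorphism $\delta=\mathrm{Ad}(\tau)\circ\sigma$ preserves $I$, and so permutes the nodes of the affine Dynkin diagram. Consider the part of the diagram belonging to $J_i$. Its connected components are permuted transitively by $\delta$. The $\delta$-orbits of its nodes correspond to the vertices of an alcove in the building of $J_i(\Q_p)$, so there are $\operatorname{rank}_{\Q_p}J_i+1$ of them.

Let $l(w)\leq r$, and let $\Sigma$ be the union of the $\delta$-orbits of the simple reflections occurring in $w$. These reflections belong to factors with $\mu_i\neq1$, and $\Sigma$ consists of at most $r$ orbits. So $\Sigma$ omits an orbit in every factor, and hence a node in every connected component. It therefore defines a $\delta$-stable parahoric subgroup $P_\Sigma$, and $Iw\tau I\subset P_\Sigma\tau$. By Lang's theorem, every element of $P_\Sigma\tau$ is $\sigma$-conjugate to $\tau$ under $P_\Sigma$.
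\end{proof}

\subsection{\'Etale local systems}
The local system $\mathcal{L}_W$ is the one associated with $W$ and the tower of finite \'etale covers of $\Sh$ obtained by shrinking the level at $\ell$; see \cite[\S6.2]{Yu}.

By Rapoport-Zink uniformization (\cite{Kim}, \cite[\S7.2]{XZ}), the basic locus is covered by finitely many irreducible components of the reduced Rapoport-Zink space. These are projective varieties, and their maps to $\Sh$ lift compatibly to all levels prime to $p$. Hence $\mathcal{L}_W$ is constant on each of them.

\subsection{Main theorem}
\begin{proof}[Proof of Theorem \ref{main}(1)]
There is nothing to prove unless $r\geq2$. We apply Theorem \ref{key} to the relevant connected component $Y\subset\bar Y$ of $\Sh\subset\overline{\Sh}$. We take the first $c=d-r$ hyperplanes of Lemma \ref{hasse}, and $e=d-r+2$. Here $c\geq 0$, because the dimension of an irreducible hermitian symmetric domain is at least the absolute rank of its group.

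By Lemma \ref{small}, $Y_c$ lies in the basic locus. So hypothesis (a) holds by \S5.2.

Hypothesis (b) is empty in the proper case. In the Siegel case, (EO3) gives $\dim(\bar Y_i\setminus Y_i)\leq d-i-g$. We have $g\geq2r\geq r+2$, so this is at most $e-i-4$.

The image of $T$ has dimension at least $d-(r-2)=e$, and the theorem follows.
\end{proof}

\subsection{Non-vanishing of the Mordell-Weil rank}
We now prove Theorem \ref{main}(2), and keep its notation. The variety $Y$ is proper because $F\neq\Q$. The only factor $J_i$ with $\mu_i\neq1$ is an adjoint unitary group in $n\geq5$ variables, so $r\geq2$. Let $A$ be the universal abelian scheme over $Y$.

\subsubsection{Construction of $B_m$}
The idea of multiplying Frobenius twists to obtain abelian schemes with non-minuscule monodromy is due to B\"ultel \cite{Bul}.

For $0\leq i<m$, the Frobenius twist $Y^{(p^i)}$ is a component of the mod $p$ fibre of a conjugate unitary Shimura variety. Its hermitian space $V_i$ has the signature of $V$ moved by $\sigma^i$. Since $m\leq f$, the spaces $V_i$ are indefinite at distinct real places of $F$.

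So at each embedding of $E$, at most one factor of the Hodge structure $V_0\otimes_E\dots\otimes_EV_{m-1}$ has two Hodge types. The tensor product then has one Hodge type there, or two adjacent ones. There is consequently an $E$-Hodge structure $N$ of rank one such that $V_0\otimes_E\dots\otimes_EV_{m-1}\otimes_EN$ has type $\{(-1,0),(0,-1)\}$. By weak approximation, we may polarize $N$ by a form which is a unit at $p$.

This gives a morphism of Shimura data from the product of the $m$ unitary data and the torus datum of $N$ to a Siegel datum. It respects the hyperspecial subgroups. By the extension property \cite{Kis}, it induces a morphism of canonical integral models at small enough levels. Fix a $k$-point of the model of the torus datum. Let $B_m$ be the pullback of the universal abelian scheme along the map $Y\to\prod_iY^{(p^i)}$ given by the relative Frobenius morphisms.

Each $A^{(p^i)}$ is isogenous to $A$. Hence
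$$
V_\ell B_m\cong(V_\ell A)^{\otimes_Em}\otimes_EN_\ell ,
$$
where $N_\ell$ is constant and free of rank one over $E\otimes\ql$. Thus $B_m$ has the required weight.

\subsubsection{The rank}
Let $\V=V_\ell B_m$. We show that every class in $\HH^1(Y,\V)$ is a Tate class.

At a basic point, a power of Frobenius acts on $V_\ell A$ and on $N_\ell$ through elements $u\in E^\times$ which are units away from $p$, with $u\bar u$ a power of $p$. Every prime of $E$ above $p$ is fixed by complex conjugation. So $u/\bar u$ is a unit all of whose conjugates have absolute value one, that is, a root of unity. Therefore $B_m$ is supersingular over the basic locus.

Let $Z=Y\cap\Sh_{\leq1}$. By Lemma \ref{hasse}, $Z$ is a curve without isolated points, and $Y\setminus Z$ is a union of $d-1$ affine open sets. Artin vanishing gives $\HH^1_c(Y\setminus Z,\V)=0$. So $\HH^1(Y,\V)$ embeds in $\HH^1(Z,\V)$.

For $l(w)=1$, the set $\Sigma$ in the proof of Lemma \ref{small} is a single orbit. By \cite[Proposition 2.2.1]{GH} and uniformization, $Z$ is covered, up to universal homeomorphism, by the projective Deligne-Lusztig curves of the reductive quotients of these $P_\Sigma$. The quotients are of type $A$ and have relative semisimple rank one, so the curves are projective lines or Hermitian curves. Their Jacobians are supersingular, and $\V$ is constant on them.

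The group $\HH^1(Y,\V)$ is pure of weight zero. By \eqref{kernel}, it embeds in a sum of groups $\HH^1(C,\ql)\otimes\V_x$, where $C$ is one of these curves and $x$ is a basic point. All eigenvalues of Frobenius on such a group are roots of unity, as we wished to show.

The proof of part (1) shows that all these classes are algebraic. Lemma \ref{basic}(1) and smooth proper base change now give
$$
\operatorname{rank}B_m(k(Y))=\dim_{\ql}\HH^1(Y,\V)=\dim_\Q\HH^1(Y_{\mathbb C},V^{\otimes_Em}).
$$

\subsubsection{Positivity}
We use the theta series of Kazhdan and Borel-Wallach, keeping track of the level at $p$. Write $Y_{\mathbb C}=\Gamma\backslash\mathbb{B}^{n-1}$. For small level, $\Gamma$ is a congruence subgroup of $\mathrm{SU}(V)$ which is hyperspecial at $p$. The representation $V^{\otimes_Em}\otimes_\Q\mathbb{C}$ contains the $m$-th symmetric powers of the standard representation of $\mathrm{SU}(n-1,1)$ and of its dual.

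By \cite[VIII.2]{BW}, the restriction of the Weil representation to $\mathrm{SU}(n-1,1)$ has an irreducible summand $\pi_\infty$ whose first $(\mathfrak g,K_\infty)$-cohomology with coefficients in one of these two symmetric powers is nonzero. The metaplectic cover splits over the adelic points of $\mathrm{SU}(V)$, compatibly with the rational points. So a Schwartz function $\Phi=\Phi_\infty\otimes\Phi_p\otimes\Phi^p$ on a Lagrangian subspace $\Lambda$ of the symplectic $\Q$-space underlying $V$ gives an automorphic function
$$
\theta_\Phi(g)=\sum_{x\in\Lambda(\Q)}(g\Phi)(x).
$$

Take $\Phi_\infty$ to be the product of a nonzero $K_\infty$-finite vector of $\pi_\infty$ with the Gaussians at the definite places. The Gaussians are fixed by the compact factors. Take $\Phi_p$ to be the spherical vector of the self-dual lattice, which is fixed by the hyperspecial subgroup because $p$ is odd.

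By weak approximation there is an $x\in\Lambda(\Q)$ with $\Phi_\infty(x)\Phi_p(x)\neq0$. Let $\Phi^p$ be the characteristic function of a small neighbourhood of $x$. Since $\Phi_\infty$ decreases rapidly, the term of $x$ dominates the sum, and $\theta_\Phi(1)\neq0$.

Hence $\pi_\infty$ occurs in $L^2(\Gamma\backslash\mathrm{SU}(n-1,1))$ for every sufficiently small level prime to $p$. Matsushima's formula gives $\HH^1(Y_{\mathbb C},V^{\otimes_Em})\neq0$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
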